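# Compact almost Einstein Hermitian surfaces and the classification of Bach-flat Kähler surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify compact Bach-flat Kähler surfaces of non-constant scalar curvature, settling the case left open by LeBrun. This completes the Derdziński–Maschler classification of compact Kähler manifolds that are almost everywhere conformally Einstein. More generally, we classify all Hermitian metrics on compact complex surfaces that are almost everywhere conformally Einstein. The list contains one new family, on the Inoue–Hirzebruch surfaces associated with the golden ratio.

## 1. Introduction

An *almost Einstein structure* on a connected manifold is a metric $g$ with a smooth function $\tau\not\equiv0$ such that $h=\tau^{-2}g$ is Einstein off $Z=\tau^{-1}(0)$. We identify $(g,\tau)$ with $(u^2g,cu\tau)$ for functions $u>0$ and constants $c\ne0$, and we work up to biholomorphism.

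### Previous results

Derdziński and Maschler [DM1, DM2] classified the compact Kähler examples with non-constant $\tau$ in complex dimension $m\ge3$. For $m=2$ they needed the extra hypothesis $d\tau\wedge d\Delta\tau=0$, which reduces the problem to an ODE.

For Hermitian metrics on compact complex surfaces, LeBrun [L2] settled the case $Z=\emptyset$. Then $h$ is Kähler–Einstein, the Page metric, or the Chen–LeBrun–Weber metric [CLW].

A Kähler surface with non-constant scalar curvature $s$ is Bach-flat exactly when $(g,s)$ is almost Einstein [De]. LeBrun [L3] showed that if such a surface is compact and $Z\neq\emptyset$, then it is a possibly blown-up ruled surface, cut by $Z$ into two Poincaré–Einstein manifolds. Examples are due to Hwang–Simanca [HS] and Tønnesen-Friedman [TF]. LeBrun left this case unclassified and wrote that the special features of these examples "seem most likely to just be artifacts of the method of construction". Li and Liu [LL] have since shown that conformally Kähler Poincaré–Einstein 4-manifolds come in infinite-dimensional families.

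### New results

**Theorem A.** *Let $(g,\tau)$ be an almost Einstein structure on a compact connected complex surface $M$, with $g$ Hermitian and $Z\ne\emptyset$. Then it belongs to one of the following four families. Conversely, all their members are almost Einstein.*

1. *$M=\mathbb P(\mathcal O\oplus L)$ over a compact Riemann surface $\Sigma$, with $k=\deg L>\max(0,\chi(\Sigma))$. Let $t\in(0,1)$ be the unique solution of*
$$\frac t{1-t}+\frac{3t^3}{1+t^3}=1-\frac{\chi(\Sigma)}k .\tag{1}$$
*Then $\tau=s=x\in[-t,1]$, and $g$ is the Kähler metric*
$$g=A\,g_\Sigma+\frac AP\,dx^2+\frac PA\,\vartheta^2,\qquad d\vartheta=A'\omega_\Sigma,\tag{2}$$
$$A=(1-t)x+t,\qquad 12P=(1-x)(x+t)\Big[(1-t)x^2+(1+t^2)\Big(x+\frac t{1-t}\Big)\Big].$$
*Here $g_\Sigma$ has constant curvature and area $24\pi k/(1+t^3)$.*

2. *$M=\mathbb P(\mathcal O\oplus L)$ with $\deg L=0$ and $\Sigma$ of genus at least 2. The metric is locally the product of the hyperbolic plane and the unit sphere, and $\tau$ is the height function on the sphere.*

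3. *$M$ is the Hopf surface $(\mathbb C^2\setminus0)/\langle(z_1,z_2)\mapsto(\lambda z_1,\lambda e^{i\alpha}z_2)\rangle$, with $\lambda>1$ and $\alpha\in\mathbb R$, and $h=|dz|^2/(\operatorname{Re}z_1)^2$.*

4. *$M$ is the hyperbolic Inoue (Inoue–Hirzebruch) surface $M_n$, $n\geq1$, with the structure constructed in §5. Here $b_2(M_n)=2n$, and $g$ is anti-self-dual but not conformally flat.*

Families 3 and 4 have $b_1=1$, and family 2 is scalar-flat. Together with [De], [L2] and [DM2], this gives two corollaries.

**Corollary B.** *A compact connected Bach-flat Kähler surface with non-constant scalar curvature is conformal to the Page or Chen–LeBrun–Weber metric, or is homothetic to a metric of family 1. In particular, if $s$ changes sign, the surface is a $\mathbb{CP}^1$-bundle and the metric is one of those in [HS, TF].*

**Corollary C.** *In complex dimension $m\ge2$, the only compact Kähler almost Einstein structure with non-constant $\tau$ that is missing from the list of [DM2] is the Chen–LeBrun–Weber structure.*

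Family 4 is new. Anti-self-dual Hermitian metrics exist on all hyperbolic Inoue surfaces [FP], and ours come from Joyce's ansatz [Jo]. Noncompact toric self-dual Einstein metrics, and the role of curves of self-intersection $\le-3$ in them, are treated in [CS]. The new point is that the Einstein equation closes up on a compact Inoue–Hirzebruch surface for the golden ratio, and only for it.

We use LeBrun's Morse–Bott viewpoint [L3]. The main tool is identity (3) below, which determines the sum of the weights of $J\nabla\tau$ at a fixed point from the value of $\tau$ there.

## 2. Preliminaries

Write $\Delta=\operatorname{tr}\operatorname{Hess}$, denote trace-free parts by a subscript 0, and put
$$E=\tau\operatorname{Ric}_0+2\operatorname{Hess}_0\tau,\qquad \kappa=s\tau^2+6\tau\Delta\tau-12|\nabla\tau|^2 .$$
Off $Z$, the metric $h$ has trace-free Ricci tensor $E/\tau$ and scalar curvature $\kappa$. So $(g,\tau)$ is almost Einstein exactly when $E\equiv0$. In that case $Z$ has empty interior [Go].

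**Lemma 1.** *Let $\tau$ be a non-constant function on a connected Kähler surface, and let $\xi=J\nabla\tau$.*

*(a) If $\xi$ is Killing, then*
$$4\operatorname{div}E=\tau\,ds-s\,d\tau,\qquad 12E(\nabla\tau,\cdot)=-d\kappa+\tau(\tau\,ds-s\,d\tau),$$
*and $|E|\,|\nabla\tau|=2|E(\nabla\tau,\cdot)|$.*

*(b) If $E=0$, then $\xi$ is a holomorphic Killing field, $\kappa$ is constant, and $s=\varepsilon\tau$ for a constant $\varepsilon$.*

*Proof.* The field $\xi$ is Killing exactly when $\operatorname{Hess}\tau$ is $J$-invariant. It is then holomorphic, and $d\Delta\tau=-2\operatorname{Ric}(\nabla\tau,\cdot)$. The first two identities follow from this, the contracted Bianchi identity, and $\operatorname{div}\operatorname{Hess}\tau=d\Delta\tau+\operatorname{Ric}(\nabla\tau,\cdot)$. The third holds because $E$ has eigenvalues of the form $(e,e,-e,-e)$.

If $E=0$, then $\operatorname{Hess}\tau$ is $J$-invariant, so $\tau\,ds=s\,d\tau$ and $d\kappa=0$. On the connected dense set $\{\xi\ne0\}$ we get $ds=\varepsilon\,d\tau$ and $s=\varepsilon\tau$ for a function $\varepsilon$. Hence $d\varepsilon=0$. ∎

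**Reduction to Kähler geometry.** Let $(M,g,\tau)$ be as in Theorem A. By the Riemannian Goldberg–Sachs theorem [AG], the Lee form of an Einstein Hermitian surface has anti-self-dual differential. This differential is conformally invariant, so by density the same holds for $g$ on $M$. An exact anti-self-dual form on a compact manifold vanishes, so the Lee form is closed.

Thus on the universal cover $\hat M$ we may choose a representative $(g,\tau)$ with $g$ Kähler. The group $\Gamma=\pi_1(M)$ acts by
$$\gamma^*g=\lambda(\gamma)^2g,\qquad\gamma^*\tau=\lambda(\gamma)\tau,$$
for a homomorphism $\lambda:\Gamma\to\mathbb R_{>0}$.

On $Z$ we have $\kappa=-12|\nabla\tau|^2\le0$. We exclude $\kappa=0$ as in [L3]. In that case, at each zero of $\tau$ we would have $d\tau=0$ and $\operatorname{Hess}\tau=cg$, with $c\ne0$ because $\xi\not\equiv0$. In normal coordinates $y$, this gives $h=(1+o(1))\,4|dy|^2/(c^2|y|^4)$. So $(M\setminus Z,h)$ would be complete and Ricci-flat with asymptotic volume ratio at least 1, hence equal to $\mathbb R^4$ by Bishop–Gromov. Then $M$ would be homeomorphic to $S^4$, contradicting $c_1^2=2\chi+3\operatorname{sign}$.

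Hence $\kappa<0$, and 0 is a regular value of $\tau$. At a critical point, $\operatorname{Hess}\tau$ has eigenvalues $(a,a,b,b)$. We call $a,b$ the *weights*. The definition of $\kappa$ gives
$$a+b=f(\tau),\qquad f(x)=\frac{\kappa-\varepsilon x^3}{12x}.\tag{3}$$

## 3. The Kähler case: no isolated critical points

In §§3–4, $\lambda$ is trivial, so $(M,g)$ is compact Kähler. It is extremal, since $s=\varepsilon\tau$. Multiplying $\tau$ by a constant, we assume $\varepsilon\in\{0,1\}$.

As for any moment map, the minimum set and the maximum set of $\tau$ are each a point or a connected curve. All other critical points are isolated saddles. Call a critical point *negative* or *positive* according to the sign of $\tau$ there. Put $x_0=\min\tau<0$. Since $f(x_0)>0$, we have:

$$\begin{gathered}f\text{ is positive and strictly increasing on }[x_0,0),\\ f\text{ is negative and strictly concave on }(0,\infty).\end{gathered}\tag{4}$$

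**Proposition 2.** *The function $\tau$ has no isolated critical point.*

We suppose that it has one and derive a contradiction in §§3.1–3.2.

### 3.1 Reduction to the toric case

**Lemma 3.** *The minimum is isolated, and $\xi$ is tangent to a Hamiltonian 2-torus of holomorphic isometries.*

*Proof.* The closure of the flow of $\xi$ fixes a point, so it is a torus of rank 1 or 2. In rank 2 there is nothing to prove. In rank 1, divide all weights by a constant $c>0$ so that they become the integer weights of an effective circle action. This action extends to $\mathbb C^*$.

We use the standard description of such actions [OW, Ka]. The saddles are partitioned into *chains* $p_1,\dots,p_{n-1}$ along which $\tau$ increases. The point $p_i$ has weights $(k_{i+1},-k_i)$, with positive integers $k_i$. The points $p_{i-1},p_i$ are joined by a smooth rational curve of self-intersection $-e_i$, where
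$$e_ik_i=k_{i-1}+k_{i+1}.$$
The orbit descending from $p_1$ ends in the minimum set. If $k_1>1$, then the minimum is isolated and this orbit is one of its two coordinate axes, of weight $k_1$. The same holds for $k_n$ and the maximum.

*The shape of a chain.* Put $f_i=k_{i+1}-k_i=f(\tau(p_i))/c$, so that $f_i-f_{i-1}=(e_i-2)k_i$. Let $f_{\min}\ge k_1$ and $f_{\max}$ be the weight sums at the extrema. Let $p_1,\dots,p_{j-1}$ be the negative saddles of the chain. By (4), $f_{\min}<f_1<\dots<f_{j-1}$. Therefore
$$k_{i+1}>2k_i\quad(1\le i<j),\qquad f_i\ge k_i+2\quad(2\le i<j).\tag{5}$$

Suppose the chain has both negative and positive saddles. Then $k_j>k_{j\pm1}$, so $e_j=1$. Hence $k_{j+1}=f_{j-1}>k_{j-1}$ and $k_j<2k_{j+1}$.

If $p_{j+1}$ exists, then $k_{j+1}<k_j+k_{j+2}<3k_{j+1}$. So $e_{j+1}=2$ and $f_{j+1}=f_j=-k_{j-1}$. A further saddle would have $f_{j+2}<f_{j+1}$ by strict concavity, whereas $k_{j+1}>k_{j+2}$ gives $e_{j+2}\ge2$. So there are at most two positive saddles, and
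$$k_n=f_{j-1}>1\ \text{ if there is one},\qquad k_n=f_{j-1}-k_{j-1}\ \text{ if there are two}.$$

Call a chain *exceptional* if $k_1=k_n=1$. Such a chain has saddles of both signs. By the last display and (5), it has $j=2$ and $(k_i)=(1,3,2,1)$. Then $f_{\min}<2$, and $f_{\max}<-1$ by concavity. So an exceptional chain can exist only if the minimum is a curve and the maximum is a point. It also requires $\varepsilon=1$, because $f$ takes the value $-c$ twice.

*The minimum is not a curve.* Suppose it is a curve $\Sigma_0$. All chains then have $k_1=1$. If the maximum were a curve too, every chain would be exceptional. There would then be no chains and no isolated critical points.

So the maximum is a point, with value $x_1$ and weights $(-m,-m')$, and $\Sigma_0$ is rational. For a unit vector $V$ tangent to $\Sigma_0$, the equation $E=0$ gives
$$\operatorname{Ric}(V,V)=\varepsilon x_0/4+f(x_0)/x_0<0.$$
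By adjunction, $-\Sigma_0^2\ge3$. The localization formulas, summed over saddles $p$ with weights $(k'_p,-k_p)$, give
$$3\le-\Sigma_0^2=\sum_p\frac1{k_pk_p'}-\frac1{mm'},\tag{6}$$
$$0<\frac{c\operatorname{Area}\Sigma_0}{2\pi}=\frac{x_1-x_0}{mm'}-\sum_p\frac{\tau(p)-x_0}{k_pk_p'}.\tag{7}$$

Let $N$ be the number of exceptional chains. Each contributes 1 to the sum in (6). Let $\ell\in\{0,1,2\}$ count those of $m,m'$ that exceed 1. There are at most $\ell$ other chains. Each starts with a negative saddle and has $k_n\ge2$, so by (5) it contributes at most
$$\tfrac13\big(1+\tfrac14+\tfrac1{16}+\cdots\big)+\tfrac16+\tfrac16<1.$$
Thus $N\ge4-\ell$. For each of the three values of $\ell$, this implies $Nmm'\ge2d$, where $d=m+m'\ge2$.

The positive saddles of every exceptional chain lie at the two positive roots $y<y'$ of $f=-c$, that is, of $x^3-12cx-\kappa$. Hence $12c=y^2+yy'+y'^2$. By (7),
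$$x_1-x_0>2d\Big(\frac{y'-x_0}2+\frac{y-x_0}6\Big),\qquad\text{so}\qquad x_1>d\Big(y'+\frac y3\Big).$$
Therefore $x_1^2>2d(y'+y/3)^2>12cd$. But $f(x_1)=-cd$ gives $x_1^2<12cd$, a contradiction.

*The surface is toric.* The minimum is now isolated, so there are no exceptional chains. Blow up each isolated extremum repeatedly, following the Euclidean algorithm on its weights, until it is replaced by a pointwise fixed $(-1)$-curve. By [OW], the resulting surface $M'$ is an iterated blow-up of a Hirzebruch surface at fixed points. The two extremal curves are sections, and the sum of their self-intersections is at most minus the number of singular fibres.

If both extrema were isolated, this sum is $-2$, so there are at most two singular fibres. If the maximum is a curve, every chain has $k_n=1$ and hence $k_1>1$. Then only the fibres containing the two axes at the minimum can be singular.

In either case $M'$ is toric, and so is $M$. By Calabi's theorem [Ca], the connected isometry group of an extremal metric is maximal compact in $\operatorname{Aut}_0(M)$. It therefore has rank 2, and $\xi$ lies in a maximal torus. This torus is Hamiltonian because $M$ is simply connected. ∎

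### 3.2 The toric case

Now $\tau$ is an affine function on the Delzant polygon $\Pi$, and it attains its minimum only at a vertex. Let $d\sigma$ be the lattice measure on $\partial\Pi$. Donaldson's integration by parts [Do1] gives, with a normalizing constant $C>0$,
$$\mathcal L(\psi):=\int_{\partial\Pi}\psi\,d\sigma-C\int_\Pi s\,\psi\ \ge0$$
for every smooth convex $\psi$. By approximation this also holds for piecewise affine convex $\psi$. In particular $\mathcal L$ vanishes on affine functions. Hence $\varepsilon=1$. Also $M\ne\mathbb{CP}^2$, since on a triangle this vanishing forces the affine function $s$ to be constant.

For an edge, let $e$ denote minus the self-intersection of the corresponding curve. We speak of *0-edges* and *2-edges* according to the value of $e$.

**Lemma 4.** *A 0-edge contains every maximum point of $\tau$.*

*Proof.* In suitable lattice coordinates, the edge is $\{z=0\}$ and
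$$\Pi=\{0\le y\le y_1,\ 0\le z\le H(y)\},$$
with $H$ concave. Write $s=\tau=\text{const}+\alpha y+\beta z$, and take the convex function $\psi=z-H(y)/2$.

The vertical edges contribute nothing to $\int_{\partial\Pi}\psi\,d\sigma$. We have $d\sigma=dy$ on the bottom edge and $d\sigma\le dy$ on the graph of $H$. So the boundary integral is at most 0, and
$$0\le\mathcal L(\psi)\le-\frac{C\beta}{12}\int H^3dy .$$
Thus $\beta\le0$. Since the minimum is isolated, $\beta<0$. ∎

Suppose $\tau$ increases along an edge from $p$ to $q$. The weights at $p$ and $q$ are $(k,n_p)$ and $(-k,n_q)$, with $k>0$ and $n_q-n_p=ek$. So
$$f(\tau(q))-f(\tau(p))=(e-2)k.\tag{8}$$

Call an edge *special* if $e\le1$. By (4) and (8), edges in $\{\tau<0\}$ have $e\ge3$, and the two edges crossing $\{\tau=0\}$ are special. Call a special edge in $\{\tau>0\}$ a *top edge*. We need three facts.

**(i)** *There are one or two top edges, and each contains the maximum set. If there are two, they are adjacent and one has $e=1$.*

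On an edge in $\{\tau>0\}$ along which $\tau$ increases, $n_p<-k$. Unless $q$ is an isolated maximum, $n_q\ge0$, and then $e\ge2$. So top edges contain the maximum set. If two edges meet at an isolated maximum with $k\ge k'$, the first has $ek>k-k'\ge0$. Finally, the convex hull of the primitive normals has at least three vertices, and each belongs to a special edge. So a top edge exists.

**(ii)** *Every 2-edge is adjacent to a top edge. In particular there are at most two 2-edges.*

A 2-edge lies in $\{\tau>0\}$, and by (i) it is not the maximum set. If its upper end $q$ is a maximum, the other edge at $q$ is a top edge by (i). Otherwise (8) and strict concavity show that the next edge upwards is special.

Since $M\ne\mathbb{CP}^2$, it has a toric ruling. The edges form two sections $S,S'$ and two fibres $F,F'$. Each fibre is either a single 0-edge or is singular. A singular fibre has all $e\geq1$ and contains a $(-1)$-curve.

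**(iii)** *A singular fibre with only one special edge is $(2,1,2)$, and its middle edge is the only top edge.*

Such a fibre arises from $(2,1,2)$ by repeatedly blowing up a node on the $(-1)$-curve. Suppose at least one such blow-up occurs. Then the fibre has an interior 2-edge adjacent to the special edge, and an end 2-edge not adjacent to it. By (ii), the first makes the special edge a top edge. By (i) it is the only one, so the second violates (ii). In $(2,1,2)$, both ends of the middle edge are positive, so it is a top edge, and by (i) it is the only one.

**End of the proof of Proposition 2.** By Lemma 4, $F$ and $F'$ are not both 0-edges. Noether's formula says $\sum(3-e)=12$. There are at most four special edges and at most two 2-edges. If both sections had $e\ge1$, the sum would be at most $3+2+2+2+1+1=11$. So we may assume $e(S')\le0$.

The fibres therefore contain at most three special edges in total, and at most two if there is only one top edge. By (iii), they cannot both be singular. Say $F$ is a 0-edge and $F'$ is singular.

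By Lemma 4 and (i), $F'$ contains no top edge. By (iii), it contains two special edges, which must be the two crossing edges. Then $F$ and $S'$ are both top edges with $e\le0$. This contradicts (i). ∎

## 4. The Kähler case: the metrics

By Proposition 2, the critical set consists of two curves, at levels $x_0<0<x_1$. So $\xi$ generates a circle action that is free off these curves, and $M=\mathbb P(\mathcal O\oplus L)\to\Sigma$. The nonzero weights on the two curves are $a>0$ and $-a$.

Let $g_\Sigma$ have constant curvature $K$. Put $x=\tau$ and $Q=|\nabla\tau|^2$, and write
$$g=w\,g_\Sigma+Q^{-1}dx^2+Q\,\vartheta^2,\qquad p=wQ .$$
The standard formulas for this form of metric [L1] are $sw=2K-\Delta_\Sigma\log p-p_{xx}$ and $w\Delta\tau=p_x$. Hence, as in [LL],
$$p_{xx}+\Delta_\Sigma\log p=2K-\varepsilon xw,\qquad(\kappa-\varepsilon x^3)w=6xp_x-12p .\tag{9}$$

Let $A(x)$ and $P(x)$ be the averages of $w$ and $p$ over $\Sigma$. Then $A$ is positive and affine, with $|A'|\operatorname{Area}(g_\Sigma)=2\pi|\deg L|/a$. Also $P>0$ on $(x_0,x_1)$, and
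$$P''=2K-\varepsilon xA,\qquad(\kappa-\varepsilon x^3)A=6xP'-12P,\tag{10}$$
$$P(x_0)=P(x_1)=0,\qquad P'(x_0)=2aA(x_0),\qquad P'(x_1)=-2aA(x_1).\tag{11}$$

**The case $\varepsilon=0$.** The function $q=p-P$ vanishes at $x_0$ and $x_1$, and it satisfies $q_{xx}+\operatorname{div}_\Sigma(p^{-1}\nabla_\Sigma q)=0$. By the maximum principle $p=P$, and then $w=A$ by (9). Since $P$ is quadratic, (11) makes $A$ constant. Now (10) gives $P=Kx^2-\kappa A/12$ with $K<0$. This is family 2.

**The case $\varepsilon=1$.** By (11), formula (2) with these $A,P$ defines a smooth Kähler metric on $M$. It lies in the same class as $g$, because the fibres and sections have the same areas. By (10) its scalar curvature is $x$, so it is extremal. Extremal metrics in a Kähler class are unique up to automorphisms [BB]. So $g$ has the form (2), with $\tau=s=x$.

The condition $f(x_0)=-f(x_1)$ reads $\kappa(x_0+x_1)=x_0x_1(x_0^2+x_1^2)$. Hence $x_0+x_1>0$. Scale $g$ so that $x_1=1$ and $x_0=-t$, with $0<t<1$. Then
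$$\kappa=-\frac{t(1+t^2)}{1-t},\qquad a=\frac{1+t^3}{12(1-t)}.$$
If $A=\alpha+\beta x$, then (10) gives
$$12P=-\beta x^4-2\alpha x^3+12Kx^2-2\kappa\beta x-\kappa\alpha .$$
The conditions $P(-t)=P(1)=0$ force $\alpha:\beta=t:(1-t)$. After rescaling $g_\Sigma$, we obtain the $A$ and $P$ of family 1, with
$$12K=\frac{1-2t-2t^3+t^4}{1-t},\qquad\operatorname{Area}(g_\Sigma)=\frac{24\pi k}{1+t^3},\qquad k=|\deg L| .$$
Gauss–Bonnet is now exactly equation (1). Its left side increases from 0 to $\infty$ on $(0,1)$. So a solution exists if and only if $k>\chi(\Sigma)$, and it is unique.

Conversely, the data of families 1 and 2 satisfy (10) and (11). So $s=\varepsilon\tau$ and $\kappa$ is constant, and Lemma 1(a) gives $E=0$.

## 5. The new examples

### 5.1 Joyce's ansatz

We use the ansatz in Donaldson's form [Do2]. On the free part of a Kähler surface with an isometric Hamiltonian $T^2$-action, there are local holomorphic coordinates $u^j+i\theta^j$ with
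$$\omega=\sum d\mu_j\wedge d\theta^j,\qquad g=\sum H_{ij}(du^idu^j+d\theta^id\theta^j),\qquad H=\partial\mu/\partial u .$$
Let $\rho=\sqrt{\det H}$, and let $*$ be the Hodge star of the orbit space. Linear algebra gives
$$d\mu_1=-\rho*du^2,\qquad d\mu_2=\rho*du^1.\tag{12}$$
The Ricci form is $-i\partial\bar\partial\log\rho^2$, and the Laplacian of an invariant function $\psi$ is proportional to $d(\rho*d\psi)$. So $s=0$ if and only if $\rho$ is harmonic on the orbit space. In a conformal coordinate $\zeta=\eta+i\rho$, (12) then says that the $u^j$ are axisymmetric harmonic functions on $\mathbb R^3$.

Conversely, take two such functions with $D=\det(u_\eta,u_\rho)>0$, and define $\mu$ by (12). Then $\sum d\mu_j\otimes du^j=\rho D(d\eta^2+d\rho^2)$ and $\det(\partial\mu/\partial u)=\rho^2$. So we obtain a scalar-flat Kähler metric.

### 5.2 The data

Let $\varphi=(1+\sqrt5)/2$ and $G=\operatorname{diag}(\varphi^{-1},-\varphi)$. For $j\in\mathbb Z$ put
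$$\nu_j=(\varphi^{-j},(-\varphi)^j)\in\mathbb R^2,\qquad I_j=(-1)^j\cdot(\varphi^{2j-2},\varphi^{2j+2})\subset\mathbb R .$$
Then $G\nu_j=\nu_{j+1}$ and $\nu_{j+2}=\nu_j-\nu_{j+1}$. So the $\nu_j$ span a $G$-invariant lattice $\Lambda$, each pair $(\nu_j,\nu_{j+2})$ is a basis, and $\nu_{j-2}+\nu_{j+2}=3\nu_j$.

The intervals $I_j$ tile $\mathbb R\setminus0$. Set $\nu(t)=(\nu^1(t),\nu^2(t))=\nu_j$ on $I_j$. Then $\nu^1>0$ and $\nu^2/\nu^1$ is non-decreasing, so
$$(t'-t)\det(\nu(t),\nu(t'))\ge0.\tag{13}$$
With $R=\sqrt{\rho^2+(\eta-t)^2}$, define
$$u^1=-\frac12\int_{\mathbb R}\frac{\nu^1(t)}R\,dt,\qquad u^2=-\frac12\int_{\mathbb R}\nu^2(t)\Big(\frac1R-\frac1{|t|}\Big)dt .\tag{14}$$
These integrals converge, since $|\nu^1|\asymp|t|^{-1/2}$ and $|\nu^2|\asymp|t|^{1/2}$. They are harmonic. Differentiating, symmetrizing in $t,t'$, and using (13) gives
$$D=\frac\rho8\iint\frac{(t'-t)\det(\nu(t),\nu(t'))}{R(t)^3R(t')^3}\,dt\,dt'>0 .$$

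Let $T=\mathbb R^2/2\pi\Lambda$. Form $\hat M_\varphi$ from $\{\rho\ge0,\ \zeta\ne0\}\times T$ by collapsing the circle generated by $\nu_j$ over $I_j$, and all of $T$ over the endpoints of the $I_j$. We call these endpoints *corners*. The result is a simply connected 4-manifold.

### 5.3 Smoothness

Let $t_*$ be a corner, with $\nu=\nu_-$ on its left and $\nu=\nu_+$ on its right. Write $\zeta-t_*=\frac12(r_-+ir_+)^2$ with $r_\pm\ge0$, so that $\rho=r_-r_+$. Let $u^\pm,\theta^\pm$ be components in the basis $\nu_\pm$, and $\mu_\pm$ the dual components of $\mu$. The functions $r_\pm e^{i\theta^\pm}$ are smooth coordinates near the corner and over its two open edges.

Integrating (14) over these two edges gives $u^\pm=\log r_\pm+b^\pm$. Here $b^\pm$ is harmonic across the axis, and hence smooth in $r_-^2,r_+^2$. So the holomorphic functions
$$z_\pm=e^{u^\pm+i\theta^\pm}=r_\pm e^{i\theta^\pm}e^{b^\pm}$$
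are smooth. They are clearly local coordinates at the corner. They are local coordinates over an edge $I_j$ because, by (13), on that edge
$$\det(u_\eta,\nu_j)=\frac12\int\frac{(\eta-t)\det(\nu(t),\nu_j)}{|\eta-t|^3}\,dt>0 .$$

By (12), $d\mu_-$ is a constant multiple of $\rho*du^+$. In the conformal coordinate $r_-+ir_+$, this has the form $\alpha\,d(r_-^2)+\beta\,r_-^2\,d(r_+^2)$ with $\alpha,\beta$ smooth. So $d\mu_-\wedge d\theta^-$ is smooth, and likewise $d\mu_+\wedge d\theta^+$.

Finally, $\omega^2$ is a nonzero constant times $\rho^2|z_-z_+|^{-2}=e^{-2b^--2b^+}$ times the Euclidean volume form in $z_\pm$. So $\omega$ stays nondegenerate. Thus $g$ is a smooth scalar-flat Kähler metric on $\hat M_\varphi$.

### 5.4 The Einstein equation

Define $\Phi(\eta,\rho,\theta)=(-\varphi^2\eta,\varphi^2\rho,G\theta)$. Since $\nu(-\varphi^2t)=G\nu(t)$, we have $u\circ\Phi=Gu$. So $\Phi$ is holomorphic, and (12) gives $\Phi^*g=\varphi^2g$. It generates a free, proper, cocompact action of $\mathbb Z$. Put
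$$\tau=\mu_2=-\frac12\int_{\mathbb R}\nu^1(t)\Big(\frac{\eta-t}R+\operatorname{sgn}t\Big)dt .\tag{15}$$
Then $\Phi^*\tau=-\varphi\tau$, so $\kappa=6\tau\Delta\tau-12|\nabla\tau|^2$ is $\Phi$-invariant.

The Killing field $\xi=\partial/\partial\theta^2$ has irrational direction, so it vanishes only at the corners. The corners form a single $\Phi$-orbit, so $\kappa$ takes the same value at all of them.

Away from the corners, Lemma 1(a) with $s=0$ gives
$$|\Delta\kappa|=12|\langle E,\operatorname{Hess}\tau\rangle|\le\frac{2|\operatorname{Hess}\tau|}{|\nabla\tau|}\,|d\kappa| .$$
By cocompactness, $\kappa$ attains its maximum and minimum. If it were non-constant, the strong maximum principle would place both at corners, which is impossible. So $\kappa$ is constant, and $E=0$ by Lemma 1(a).

The almost Einstein structure therefore descends to
$$M_n=\hat M_\varphi/\langle\Phi^{2n}\rangle,$$
and $\tau$ changes sign. This surface has $\pi_1=\mathbb Z$ and $b_2=\chi=2n$. It contains two cycles of $n$ rational curves, which lift to chains of $(-3)$-curves and together form an anticanonical divisor. It is minimal, since a $(-1)$-curve would lift to a $T$-invariant curve. By Nakamura's characterization [Na], it is a hyperbolic Inoue surface. Scalar-flat Kähler metrics are anti-self-dual, and the signature $-2n$ rules out conformal flatness.

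## 6. The non-Kähler case

Now let $\lambda$ be nontrivial. Say that an object on $\hat M$ has *degree* $k$ if each $\gamma^*$ multiplies it by $\lambda(\gamma)^k$. Then $\tau$, $\xi$ and $s$ have degrees $1$, $-1$ and $-2$. Since $s=\varepsilon\tau$, it follows that $s=0$. In particular $g$ is real analytic.

Fix a smooth function $v>0$ of degree 1. A continuous function of degree $k$ is bounded by $Cv^k$, so $|\xi|$ and $|dv|$ are bounded. The metric $v^{-2}g$ descends to $M$ and is complete. Hence:

(∗) *An integral curve of a Killing field extends as long as $v$ stays bounded away from zero on it.*

### 6.1 If $\xi$ has no zeros

Then $\xi$ spans a nonsingular holomorphic foliation of $M$ with flat tangent line bundle. By Bott's vanishing theorem, the square of the first Chern class of its normal bundle is zero. So $c_1^2(M)=0$.

The Ricci form descends to $M$, represents $2\pi c_1$, and is anti-self-dual. It therefore vanishes. Now $\Delta\tau$ is a constant of degree $-1$, so it is zero, and $E=0$ gives $\operatorname{Hess}\tau=0$. A Ricci-flat Kähler surface with a nonzero parallel vector field is flat.

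By Fried's theorem [Fr], a closed similarity manifold whose holonomy is not isometric develops as a covering of Euclidean space minus a point. So $\hat M=\mathbb C^2\setminus0$ and $\Gamma\subset\mathbb R_{>0}\times U(2)$. The affine function $\tau$ has degree 1, so we may take $\tau=\operatorname{Re}z_1$. Each $\gamma$ is then $\lambda(\gamma)\operatorname{diag}(1,e^{i\alpha})$. Since $\Gamma$ acts freely and properly on the $z_1$-axis, it is infinite cyclic. This is family 3, where $h$ is hyperbolic.

### 6.2 If $\xi$ vanishes at a point $p$

**Step 1: a 2-torus acts on $\hat M$.** This needs proof because $g$ is incomplete.

Call the components of $\{\tau\ne0\}\subset\hat M$ *chambers*. Since $|\tau|\le Cv$, (∗) shows that a Killing field annihilating $\tau$ is complete on every chamber.

On the chamber containing $p$, the closure of the flow of $\xi$ is a torus $T=\mathfrak t/2\pi\Lambda$ of rank 1 or 2. Local Killing fields on a simply connected analytic Riemannian manifold extend globally [No]. So $\mathfrak t$ becomes an algebra of commuting holomorphic Killing fields on $\hat M$ that annihilate $\tau$. It integrates to an action on each chamber.

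We claim that the kernel is $2\pi\Lambda$ on every chamber. Suppose this holds on a chamber $U$, and let $U'$ adjoin $U$ along a component $Y$ of $\{\tau=0\}$. It suffices to find, for each $V\in\mathfrak t$, a point of $Y$ whose $V$-orbit exists up to time 1. Near that point the time-one map is a local isometry. It is the identity on one side of $Y$ exactly when it is the identity on the other.

The stabilizer $\Gamma_Y$ preserves $U$ and acts cocompactly on $Y$. We treat the two ranks separately.

- *Rank 1.* If $\lambda$ is trivial on $\Gamma_Y$, then $v$ is bounded away from zero on $Y$, and (∗) applies. Otherwise $v$ is unbounded on $Y$. Since $V$ is a multiple of $\xi$, the function $dv(V)$ is bounded, so a point with $v$ large enough works.
- *Rank 2.* The group $\Gamma_Y$ normalizes the flow of $\xi$ on $U$, so it preserves $\mathfrak t$ and $\Lambda$. For a basis $V_1,V_2$ of $\Lambda$, the function $|V_1\wedge V_2|/v^2$ is therefore $\Gamma_Y$-invariant, and so bounded on $Y$. The function $|V_1\wedge V_2|$ is constant along orbits. Its zeros lie in a proper complex subvariety, which cannot contain $Y$. So (∗) applies at some point of $Y$.

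This proves the claim. Hence all of $\Gamma$ preserves $\mathfrak t$ and $\Lambda$. Since $\gamma_*\xi=\lambda(\gamma)\xi$ and $\lambda$ is nontrivial, the rank is 2 and $\xi$ spans a quadratic irrational line. Let $X$ span the Galois conjugate line. Then $\gamma_*X=\pm\lambda(\gamma)^{-1}X$, so $|X|\le Cv^2$.

The field $X$ has no zero on $\{\tau=0\}$. Otherwise it would vanish along a gradient line of $\tau$, and so at a point of a chamber where $\xi\neq0$. This is impossible, because $X$ generates a dense subgroup of $T$.

Thus $\tau$ and $|X|$ are constant along $\mathfrak t$-orbits and are never both zero. By (∗), $T$ acts on all of $\hat M$. The action is Hamiltonian and is normalized by $\Gamma$. By averaging, we take $v$ to be $T$-invariant.

**Step 2: the orbit space.** The space $\hat B=\hat M/T$ is a simply connected surface with corners, locally embedded by the moment map $\mu$.

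The group $\Gamma$ acts freely on $\hat B$. Indeed, if $\gamma$ preserves a $T$-orbit, then $\lambda(\gamma)=1$. So $\gamma$ commutes with $T$ and preserves $\mu$. It then acts trivially on $\hat B$ and fixes $p$, so $\gamma=1$.

The field $v\nabla\tau$ descends to the compact surface $B=\hat B/\Gamma$. It is tangent to the edges and vanishes only at the corners. On the double of $B$, it has index 1 at local extrema and index 0 at saddles. So $2\chi(B)$ is the number of local extrema. But $\partial B\ne\emptyset$ and $\pi_1B=\Gamma$ is infinite. Hence $B$ is an annulus or a Möbius band, and all corners are saddles. Write $\Gamma=\langle\gamma\rangle$ with $\lambda_0=\lambda(\gamma)>1$.

Conformally, $\hat B$ is the closed upper half-plane minus 0, with $\gamma^2$ acting as a dilation. The function $\rho$ of §5.1 is positive and harmonic in the interior, and it vanishes on the boundary. So it is a combination of $\operatorname{Im}\zeta$ and $\operatorname{Im}(-1/\zeta)$. Since it has degree 2, only one of these occurs. We may assume that $\zeta=\eta+i\rho$, that $D>0$, and that $\gamma^2\zeta=\lambda_0^4\zeta$.

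**Step 3: the boundary data.** Each boundary ray is a bi-infinite chain of edges along which $\tau$ is strictly monotone. Since $\tau$ has degree 1, it has constant sign on each ray. Here $f(x)=\kappa/(12x)$ is increasing on both half-lines. So (8) shows that *every edge has $e\ge3$*.

Choose coordinates on $\mathfrak t$ with $X$ along the first axis and $\xi$ along the second. Let $\nu(t)\in\Lambda$ be the primitive inward normal of the edge containing $t$. Thus $u=\nu\log\rho+O(1)$ near interior points of edges, and
$$\nu(\lambda_0^4t)=\operatorname{diag}(\lambda_0^{-2},\lambda_0^2)\,\nu(t).\tag{16}$$

We use a standard fact about lattices [PP]. Consider a bi-infinite sequence in which consecutive vectors form bases and $n_{i-1}+n_{i+1}=e_in_i$ with all $e_i\ge2$. Such a sequence sweeps out an open convex cone and is its *sail*: the sequence of lattice points on the boundary of the convex hull of the lattice points in the cone.

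By (16), the normals along each ray form the sail of an open quadrant. As $|t|$ increases they move from the first axis to the second. They turn counterclockwise on one ray and clockwise on the other. So the two quadrants are adjacent.

Let $(n_i)$ be one of these sails. Consider the vectors
$$n_i-n_{i-1}+l\,n_i,\qquad 0\le l<e_i-2,$$
ordered lexicographically in $(i,l)$. They form a sequence of the same kind that turns the other way, with coefficient 3 when $l=0$ and coefficient 2 when $l>0$. This is the sail of an adjacent quadrant, so up to sign it is the sail of the other ray. That sail has no coefficient 2. Hence *all $e_i$ equal 3*.

Solve this recurrence and rescale the axes. Then $\Lambda$ is the lattice of §5.2. The normals on the positive ray are the $\nu_j$ with $j$ even. Those on the negative ray are $\delta\nu_j$ with $j$ odd, for one fixed sign $\delta=\pm1$.

The positions of the corners are also determined. In this paragraph, constants of proportionality are independent of $j$. On edge $j$, the weight of $\xi$ is $k_j\propto\varphi^{-j}$, and (12) gives $|d\tau/d\eta|\propto\varphi^{-j}$. At the corner between edges $j$ and $j+2$, (3) gives
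$$|\tau|=\frac{|\kappa|}{12(k_j-k_{j+2})}\propto\varphi^j .$$
So edge $j$ has length proportional to $\varphi^{2j}$. The edges accumulate at 0, so after scaling $g$ they are exactly the intervals $I_j$. Scale $\tau$ so that $\xi=\partial/\partial\theta^2$.

**Step 4: the metric.** Subtract from $u$ the integrals (14) formed with the present $\nu$. The difference is locally bounded near the punctured axis, so it is harmonic on $\mathbb R^3\setminus0$. Dilation by $\lambda_0^4$ multiplies its two components by $\lambda_0^{\mp2}$, up to additive constants. A harmonic function on $\mathbb R^3\setminus0$ expands in homogeneous terms of integer order. So the difference is constant.

Thus $u$ is given by (14), up to a constant. By (12) and homogeneity, $\tau$ is given by (15).

If $\delta=-1$, both factors in the integrand of (15) have the sign of $t$. Then $\tau$ does not change sign, although 0 is a regular value that it attains. So $\delta=1$, and $(\hat M,g,\tau)$ is the structure on $\hat M_\varphi$.

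Finally, $\tau$ has opposite signs on the two rays, so $\gamma$ preserves each ray. It permutes the corners, so it acts on $\hat B$ as $\Phi^{2n}$ for some $n\ge1$. Then $\gamma\Phi^{-2n}$ is a $T$-equivariant holomorphic isometry that preserves every orbit, so it lies in $T$. Since $G^{2n}-1$ is invertible, conjugation by an element of $T$ makes $\gamma=\Phi^{2n}$. This is family 4, and Theorem A is proved. ∎

## References

- [AG] V. Apostolov, P. Gauduchon, The Riemannian Goldberg–Sachs theorem, *Internat. J. Math.* 8 (1997).
- [BB] R. Berman, B. Berndtsson, Convexity of the K-energy on the space of Kähler metrics and uniqueness of extremal metrics, *J. Amer. Math. Soc.* 30 (2017).
- [Ca] E. Calabi, Extremal Kähler metrics II, in *Differential Geometry and Complex Analysis*, Springer, 1985.
- [CLW] X. Chen, C. LeBrun, B. Weber, On conformally Kähler, Einstein manifolds, *J. Amer. Math. Soc.* 21 (2008).
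- [CS] D. Calderbank, M. Singer, Einstein metrics and complex singularities, *Invent. Math.* 156 (2004); Continued fractions and Einstein manifolds of infinite topological type, arXiv:math/0508614.
- [De] A. Derdziński, Self-dual Kähler manifolds and Einstein manifolds of dimension four, *Compositio Math.* 49 (1983).
- [DM1] A. Derdziński, G. Maschler, Special Kähler-Ricci potentials on compact Kähler manifolds, *J. reine angew. Math.* 593 (2006).
- [DM2] A. Derdziński, G. Maschler, A moduli curve for compact conformally-Einstein Kähler manifolds, *Compositio Math.* 141 (2005).
- [Do1] S. Donaldson, Scalar curvature and stability of toric varieties, *J. Differential Geom.* 62 (2002).
- [Do2] S. Donaldson, A generalised Joyce construction for a family of nonlinear partial differential equations, *J. Gökova Geom. Topol.* 3 (2009).
- [FP] A. Fujiki, M. Pontecorvo, Anti-self-dual bihermitian structures on Inoue surfaces, *J. Differential Geom.* 85 (2010).
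- [Fr] D. Fried, Closed similarity manifolds, *Comment. Math. Helv.* 55 (1980).
- [Go] A. R. Gover, Almost Einstein and Poincaré–Einstein manifolds in Riemannian signature, *J. Geom. Phys.* 60 (2010).
- [HS] A. Hwang, S. Simanca, Extremal Kähler metrics on Hirzebruch surfaces which are locally conformally equivalent to Einstein metrics, *Math. Ann.* 309 (1997).
- [Jo] D. Joyce, Explicit construction of self-dual 4-manifolds, *Duke Math. J.* 77 (1995).
- [Ka] Y. Karshon, Periodic Hamiltonian flows on four dimensional manifolds, *Mem. Amer. Math. Soc.* 141 (1999).
- [L1] C. LeBrun, Explicit self-dual metrics on $\mathbb{CP}_2\#\cdots\#\mathbb{CP}_2$, *J. Differential Geom.* 34 (1991).
- [L2] C. LeBrun, On Einstein, Hermitian 4-manifolds, *J. Differential Geom.* 90 (2012).
- [L3] C. LeBrun, Bach-flat Kähler surfaces, *J. Geom. Anal.* 30 (2020).
- [LL] M. Li, H. Liu, Poincaré-Einstein 4-manifolds with conformally Kähler geometry, arXiv:2510.04928.
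- [Na] I. Nakamura, On surfaces of class VII₀ with curves, *Invent. Math.* 78 (1984).
- [No] K. Nomizu, On local and global existence of Killing vector fields, *Ann. of Math.* 72 (1960).
- [OW] P. Orlik, P. Wagreich, Algebraic surfaces with $k^*$-action, *Acta Math.* 138 (1977).
- [PP] P. Popescu-Pampu, The geometry of continued fractions and the topology of surface singularities, arXiv:math/0506432.
- [TF] C. Tønnesen-Friedman, Extremal Kähler metrics and Hamiltonian functions II, *Glasgow Math. J.* 44 (2002).
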